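\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{condition}{Condition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}

\begin{document}

\title[No quantum speedup for mixing]{No quantum speedup for mixing and hitting\\ from a single vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum algorithms that explore a graph of degree four through an oracle, starting from one given vertex, are studied.
For graphs with at most $N$ vertices and spectral gap at least $\delta$, where $N\ge\delta^{-7}$, it is proved that approximately uniform sampling requires $\Omega(\delta^{-1}\log N)$ queries.
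The lazy random walk attains this bound.
Thus the conjectured general quadratic speedup of mixing fails in the oracle model, and at most a constant factor can be gained.
The same is proved for the hitting time from a given vertex.
The proof regards an algorithm as a quantum walk with tails and compares its scattering matrix with that of a decoupled walk.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{A question concerning the mixing of Markov chains}
A reversible Markov chain with spectral gap $\delta$ comes close to its stationary distribution $\pi$ after $O(\delta^{-1}\log(1/\pi_*))$ steps, where $\pi_*=\min\pi$.
This bound underlies the Markov chain Monte Carlo method.
The quantum walk associated with the chain has a phase gap of order $\sqrt\delta$ \cite{Sz}, and the diameter of the chain is $O(\delta^{-1/2}\log(1/\pi_*))$.
Richter \cite{Ri} asked whether quantum walks can sample from $\pi$ within the latter time, and gave evidence on periodic lattices.
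A general quadratic speedup of mixing has since been conjectured (see \cite{DuBr}).

This paper answers the following question.\\
\underline{\textbf{Question}} Given one state of an arbitrary sparse reversible chain and an oracle for its transitions, can a quantum algorithm sample from $\pi$ with $\delta^{-1/2}\operatorname{polylog}(1/\pi_*)$ queries?\\
The answer is negative. In the worst case, \textbf{the classical chain is optimal up to a constant factor}, including the logarithm.

\subsection{Outline of the setting and results}
We consider connected graphs of degree four whose vertices are named by strings of $O(\log N)$ bits.
An algorithm may query the starting vertex, the neighbors of a name, and whether a name is marked.
Its workspace and its operations between queries are unrestricted.

Theorem~\ref{thm:main} states that fewer than $c\,\delta^{-1}\log N$ queries cannot distinguish a graph without marks from the same graph with almost all of its vertices marked.
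Tight lower bounds follow for sampling (Corollary~\ref{cor:mix}) and for hitting (Corollary~\ref{cor:hit}).
The bound for sampling also holds for chains whose state space is known in advance (Corollary~\ref{cor:known}).
Theorem~\ref{thm:comf} gives the corresponding bound for stationary scattering.

These are statements about oracles, and they leave room for speedups on particular chains.
Some relation between $N$ and $\delta$ is necessary. The algorithm of Apers \cite{Ap} samples with $\widetilde O(N^{1/3}\delta^{-1/3})$ steps, so our exponent $7$ cannot be replaced by a number below $2$.
We do not determine the best exponent.

\subsection{Related works on quantum walks}
The known quadratic speedups use more than one starting vertex and the transitions.
The search algorithms of \cite{Sz,MNRS,AGJK} start from a coherent encoding of $\pi$, and the sampler of \cite{WoAb} needs a slowly varying sequence of chains.
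From a single vertex, Belovs \cite{Be} detects marks in the square root of the commute time, which can be far larger than the hitting time.
Apers and Piddock \cite{ApPi} sample the first marked vertex visited by the random walk, with a quadratic speedup over the hitting time on trees; see \cite{ARZ} for recent progress on their method.
Corollary~\ref{cor:hit} shows that this speedup does not extend to all graphs.

On the negative side, unitary walks on graphs of bounded degree obey a conductance bound \cite{AAKV}, and so do all local processes that preserve $\pi$ \cite{AST}.
These bounds exclude a general speedup for such processes.
They do not apply to arbitrary algorithms, which can for instance locate a recognizable bottleneck by amplitude amplification.
Preparing the coherent encoding of a distribution can be exponentially hard \cite{AMRR}, but a sample is a much weaker output.
The recent lower bound of Li \cite{Li} concerns local search on a known lattice.
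For arbitrary sampling algorithms, we know of no earlier lower bound beyond $\delta^{-1/2}$ up to logarithmic factors.

\subsection{Related techniques in other contexts}
\subsubsection{Query lower bounds}
Random names for vertices were used in \cite{CCDFGS}.
The difficulty that a quantum algorithm may forget the path it has followed is discussed in \cite{CCG}.
Keeping the names in quantum registers follows Zhandry \cite{Zh}.
The closest earlier lower bound is due to Ambainis, Childs and Liu \cite{ACL}, who applied the polynomial method to random matchings and showed that testing expansion needs $\widetilde\Omega(N^{1/4})$ queries.

\subsubsection{Random permutations}
We interpolate an expectation as a rational function of the inverse size of a graph and apply Markov's inequality for polynomials.
This step is taken from Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}.

\subsubsection{Transducers}
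The passage from a stationary scattering state to an algorithm, used for Theorem~\ref{thm:comf}, is due to Belovs, Jeffery and Yolcu \cite{BJY}.

\subsection{Method and organization}
Our argument has a parallel in Higuchi's study of resonant tunneling \cite{Hi}.
He compares a walk $U(\e)$ on a graph with tails with a walk $U(0)$ from which a part of the graph is decoupled.
At a fixed non-resonant frequency the two scattering matrices differ by $O(\e)$.
Near a resonance they differ by almost $2$, and the \emph{comfortability}, the weight of the stationary state inside the graph, diverges \cite[Theorems 1 and 2]{Hi}.
We use an estimate in the converse direction: a walk of small comfortability cannot notice a weak coupling (Lemma~\ref{lem:disc}).

An algorithm with $T$ queries is a walk with tails of comfortability $T$.
Our parameter $\e$ is the amplitude for guessing the name of a vertex that has not been reached.
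The new point is that \textbf{the decoupled walk is unitary on graphs of every size}, even when there are more vertices than names.
We can therefore keep the algorithm fixed and let the graph tend to a tree.
On a tree, different paths to a vertex do not exist and cannot interfere, so hidden bottlenecks are crossed only at the classical rate.

Section~\ref{sec:setting} contains the definitions and results, and Section~\ref{sec:ex} gives two examples of walks with tails.
The hard graphs are constructed in Section~\ref{sec:graphs}.
The decoupled walk is analyzed in Section~\ref{sec:dec}, and the main results are proved in Section~\ref{sec:proofs}.
Appendix~\ref{app:known} treats known state spaces.

\section{Setting and main results}\label{sec:setting}
Logarithms are natural unless a base is shown. The letters $c,C$ denote positive absolute constants, and $[n]=\{1,\ldots,n\}$.

\subsection{Graphs given by an oracle}
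Fix an integer $N$, and put $r=\lceil8\log_2N\rceil$ and $\ell=r+2$.
A \emph{named graph} $G$ consists of a set $V\subset\{0,1\}^\ell\setminus\{0\}$, a root $s\in V$, and four involutions $g_1,\ldots,g_4$ of $V$ without fixed points.
The edges of color $i$ are the pairs $\{v,g_iv\}$, and parallel edges are allowed.
The lazy random walk is
\[
P=\frac12+\frac18\sum_{i=1}^4g_i .
\]
Its spectral gap is one minus its second largest eigenvalue.
Let $\mc G(N,\delta)$ be the set of named graphs with $|V|\le N$ and spectral gap at least $\delta$.
A pair $(G,M)$ is \emph{admissible} if
\[
G\in\mc G(N,\delta),\qquad M\subset V\setminus\{s\},\qquad |M|\ge(1-N^{-1/20})|V|.
\]

For a marked set $M\subset V$, the oracle acts on $u,y\in\{0,1\}^\ell$ and $i\in\{0,\ldots,5\}$ by
\[
O_{G,M}\ket{u,i,y}=\ket{u,i,y\oplus\omega(u,i)},\qquad
\omega(u,i)=\begin{cases}
s&(i=0),\\
g_iu&(1\le i\le4,\ u\in V),\\
0\cdots01&(i=5,\ u\in M),\\
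0&\text{otherwise}.
\end{cases}
\]
Since $\omega(0,1)=0$, controlled queries are included.
An \emph{algorithm with $T$ queries} consists of a finite-dimensional space $\mc A$ having the three query registers as tensor factors, a unit vector $\alpha\in\mc A$, and unitaries $\Gamma_0,\ldots,\Gamma_T$.
All of these may depend on $N$ and $\delta$. The final state is
\[
\beta(G,M)=\Gamma_TO_{G,M}\Gamma_{T-1}\cdots\Gamma_1O_{G,M}\Gamma_0\alpha .
\]
Randomness and intermediate measurements are simulated in the usual way.

\subsection{Scattering matrix and comfortability}
Following \cite{Hi}, a quantum walk on a balanced directed graph with tails is described by a unitary operator
\[
U:\mc H_0\oplus\mc H^\flat\to\mc H_0\oplus\mc H^\sharp .
\]
The three finite-dimensional spaces consist of the functions on the interior arcs, on the last arcs of the incoming tails, and on the first arcs of the outgoing tails.
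On the rest of the tails the walk is a shift.
Every such unitary arises from a graph with one interior vertex.

We only need the frequency $1$.
For each $\alpha\in\mc H^\flat$ there are $\phi\in\mc H_0$ and a unique vector $\Sigma\alpha\in\mc H^\sharp$ with
\begin{equation}\label{eq:stat}
U(\phi\oplus\alpha)=\phi\oplus\Sigma\alpha
\end{equation}
\cite[Section 5.2]{Hi}.
The isometry $\Sigma$ is the \emph{scattering matrix}.
We take $\phi$ of minimal norm and call $\mc E(U,\alpha)=\|\phi\|^2$ the \emph{comfortability}.

\subsection{Lower bounds for mixing and hitting}
The following is assumed in all results of this section.
\begin{condition}\label{cond}
One has $0<\delta\le\delta_0$ and $N\ge\delta^{-7}$, where $\delta_0$ is a sufficiently small absolute constant.
\end{condition}

\begin{theorem}\label{thm:main}
There is $c>0$ such that, for every algorithm with $T\le c\,\delta^{-1}\log N$ queries, some admissible pair $(G,M)$ satisfies
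\[
\|\beta(G,M)-\beta(G,\emptyset)\|\le N^{-1/100}.
\]
\end{theorem}

Put $t_*=\lceil\delta^{-1}\log N\rceil$.
On $G\in\mc G(N,\delta)$, the distribution of the lazy walk after $t_*$ steps from any vertex is within $\sqrt N(1-\delta)^{t_*}\le N^{-1/2}$ of uniform in total variation.
In particular, for an admissible pair the expected hitting time of $M$ from $s$ is at most $2t_*$.

\begin{corollary}\label{cor:mix}
For every algorithm with at most $ct_*$ queries to $O_{G,\emptyset}$, there is $G\in\mc G(N,\delta)$ on which its output has total variation distance at least $1-2N^{-1/50}$ from the uniform distribution on $V$.
Hence both the quantum and the classical query complexity of sampling within distance $1/2$ are $\Theta(\delta^{-1}\log N)$.
\end{corollary}

\begin{corollary}\label{cor:hit}
Although all admissible pairs have hitting time at most $2t_*$, each of the following tasks requires $\Omega(t_*)$ quantum queries:
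\begin{enumerate}
\item deciding with error at most $1/3$ whether $M=\emptyset$ or $(G,M)$ is admissible;
\item finding a vertex of $M$ with probability at least $1/2$, for every admissible pair;
\item sampling within distance $1/2$ the first vertex of $M$ visited by the random walk from $s$, for every admissible pair.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:known}
There is a family of reversible chains on the fixed state space $\{0,1\}^\ell\setminus\{0\}$, with at most nine non-zero entries in each row, spectral gap at least $c\delta$, and $\log(1/\pi_*)=\Theta(\log N)$, which has the following property.
Sampling from $\pi$ within distance $1/2$ requires $\Omega(\delta^{-1}\log(1/\pi_*))$ quantum queries to an oracle that returns the non-zero entries of a row and their positions.
\end{corollary}

\subsection{Comfortability of walks that detect marks}
An \emph{oracle walk with $j$ queries per step} is a walk $U_{G,M}$ which is a product of fixed unitaries and $j$ factors of the form $(O_{G,M}\otimes1)\oplus1$.
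Let $\Sigma_{G,M}$ be its scattering matrix.

\begin{theorem}\label{thm:comf}
Suppose that a fixed unit vector $\alpha$ satisfies $\|\Sigma_{G,M}\alpha-\Sigma_{G,\emptyset}\alpha\|\ge1$ for all admissible pairs. Then for some admissible pair,
\[
j\bigl(1+\max\{\mc E(U_{G,M},\alpha),\,\mc E(U_{G,\emptyset},\alpha)\}\bigr)\ge c\,\delta^{-1}\log N .
\]
\end{theorem}

\section{Two examples of walks with tails}\label{sec:ex}
\subsection{A resonance destroyed by marks}
This example is the walk of \cite{Be} in stationary form \cite{BJY}. It is not used in the proofs.
Replace each edge of $G$ by two opposite arcs, and attach one incoming and one outgoing tail at $s$.
At each vertex, apply a coin to the incoming amplitudes and send the results along the reversed arcs.
The coin is $-1$ on $M$. At other vertices it is $2\proj d-1$, where $d$ is the normalization of $(1,1,1,1)$, or of $(\kappa,1,1,1,1)$ at $s$, with the first entry belonging to the tails.

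Let $M=\emptyset$.
For $\kappa=0$ the tails are decoupled and $\Sigma=-1$.
For every $\kappa>0$, the constant $\phi=1/\kappa$ solves \eqref{eq:stat} with $\alpha=1$ and $\Sigma=+1$.
This is the resonant discrepancy of \cite{Hi}, and it comes with $\|\phi\|^2=4|V|/\kappa^2$.
If $M\ne\emptyset$, then $\kappa$ times a unit flow from $s$ to $M$ solves \eqref{eq:stat} with $\Sigma=-1$.
Thus marks can always be detected by scattering, and Theorem~\ref{thm:comf} bounds the price from below.

\subsection{An algorithm as a walk}\label{sec:clock}
Given an algorithm and a unitary $O$ in place of the oracle, put $\mc H_0=\mc A^{\oplus T}$, $\mc H^\flat=\mc H^\sharp=\mc A$, and
\[
U(\phi_1,\ldots,\phi_T;\alpha)=(\Gamma_0\alpha,\Gamma_1O\phi_1,\ldots,\Gamma_{T-1}O\phi_{T-1};\Gamma_TO\phi_T).
\]
The unique solution of \eqref{eq:stat} is $\phi=(\psi_1,\ldots,\psi_T)$, where $\psi_t$ is the state just before the $t$-th query.
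So $\Sigma\alpha$ is the final state and $\mc E(U,\alpha)=T$.
If $U'$ is obtained from another unitary $O'$, then
\begin{equation}\label{eq:clock}
\|(U'-U)(\phi\oplus\alpha)\|^2=\sum_{t=1}^T\|(O'-O)\psi_t\|^2 .
\end{equation}

\section{Graphs with hidden bottlenecks}\label{sec:graphs}
\subsection{Construction}
We use one external result, a special case of the theorem of Bordenave and Collins \cite{BoCo}:
for three independent uniform permutation matrices of size $n$, the norm of their sum on the orthogonal complement of the constants tends to $2\sqrt2$ in probability as $n\to\infty$.
Call a triple of permutations \emph{expanding} if this norm is at most $2.9$.

Put
\begin{equation}\label{eq:param}
q=40000\,\delta,\qquad m=\lceil N^{1/10}\rceil,\qquad k=\Bigl\lceil\frac{\log N}{40}\Bigr\rceil,\qquad B_*=\Bigl\lfloor\frac N{2m}\Bigr\rfloor .
\end{equation}
For small $\delta_0$ we have $q\le1$ and $B_*\ge N^{9/10}/5$, and we can fix an expanding triple $\tau_1,\tau_2,\tau_3$ of permutations of $[m]$.

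Let $B\ge1$ be an arbitrary integer, and let $\pi_1,\ldots,\pi_4$ be independent uniform permutations of $[B]$.
The \emph{base graph} $G_0$ has vertex set $\{0,1\}\times[B]$, root $(0,1)$, and edges $\{(0,b),(1,\pi_ib)\}$ of color $i$.
Independently for each $b\in[B]$, let $\sigma_b$ be the identity of $[m]$ with probability $1-q$, and let it be each $\tau_j$ with probability $q/3$.
The graph $G$ has vertex set $V=\{0,1\}\times[B]\times[m]$, root $s=(0,1,1)$, and involutions determined by
\[
g_i(0,b,\zeta)=(1,\pi_ib,\zeta)\quad(i\le3),\qquad g_4(0,b,\zeta)=(1,\pi_4b,\sigma_b\zeta).
\]
The first coordinate of a vertex is its \emph{parity}. Every $g_i$ changes the parity.
Thus $G$ consists of $m$ layers, joined by rare edges which look locally like all other edges.

Mark $(p,b,\zeta)$ if $\zeta$ cannot be reached from $1$ by fewer than $k$ applications of the $\tau_j^{\pm1}$, and let $M$ be the marked set.
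At most $7^{k-1}\le N^{1/20}$ layers are unmarked. Hence $s\notin M$ and $|M|\ge(1-N^{-1/20})|V|$.

\subsection{The spectral gap}
\begin{lemma}\label{lem:gap}
For $B=B_*$, one has $|V|\le N$, and with probability at least $3/4$ the spectral gap of $G$ is at least $\delta$.
\end{lemma}
\begin{proof}
The first claim is clear.
Both $B_*$ and $qB_*$ are large when $\delta_0$ is small.
By \cite{BoCo} and Chebyshev's inequality, with probability at least $3/4$ the triple $\pi_1,\pi_2,\pi_3$ is expanding and each $\tau_j$ is chosen at least $qB/6$ times.
Assume this, and put $\gamma=1/10$.

Let $f$ be a real function on $V$ with mean zero.
Write $\mc D'(f)$ and $\mc D''(f)$ for the sums of $(f(v)-f(w))^2$ over the edges $\{v,w\}$ of colors at most $3$ and of color $4$, respectively.
Decompose $f=h+f_0$, where $h=h(\zeta)$ is constant on each layer and $f_0$ has mean zero on each layer.
The expansion of the two triples gives
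\[
\mc D'(f)\ge\gamma\|f_0\|^2,\qquad
\mc D''(h)\ge\frac{qB}6\sum_{j,\zeta}\bigl(h(\zeta)-h(\tau_j\zeta)\bigr)^2\ge\frac{qB}6\,2\gamma\sum_\zeta h(\zeta)^2=\frac{q\gamma}6\|h\|^2 .
\]
Moreover $\mc D''(f)\ge\frac12\mc D''(h)-\mc D''(f_0)$ and $\mc D''(f_0)\le2\|f_0\|^2$. Therefore
\[
8\bigl(f,(1-P)f\bigr)\ge\mc D'(f)+\frac\gamma4\mc D''(f)\ge\frac\gamma2\|f_0\|^2+\frac{q\gamma^2}{48}\|h\|^2\ge\frac q{4800}\|f\|^2\ge8\delta\|f\|^2.\qedhere
\]
\end{proof}

\section{The decoupled walk}\label{sec:dec}
In this section the algorithm and the parameters $r,q,m,k$ are fixed, while $B$ is arbitrary.

\subsection{A family of oracles}
For $\mu\in\{0,1\}^r$ and a vertex $v$ of parity $p$, define the name $\nu(v,\mu)=(p,1-p,\mu)\in\{0,1\}^\ell\setminus\{0\}$.
Give each vertex $v$ a register $\mc R_v$ with orthonormal basis $\{\ket\mu\}$, and put
\[
\mc R=\bigotimes_{v\in V}\mc R_v,\qquad \e_*=2^{-r/2}\le N^{-4},\qquad \eta=\e_*\sum_\mu\ket\mu .
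\]
For $0\le\e\le\e_*$, define the unit vectors
\[
\xi_\mu(\e)=\sqrt{1-\e^2}\;\frac{\ket\mu-\e_*\eta}{\sqrt{1-\e_*^2}}+\e\eta .
\]
Then $\xi_\mu(\e_*)=\ket\mu$, whereas $\xi_\mu(0)$ is orthogonal to $\eta$.
If $u=\nu(v,\mu)$ for some $\mu$, let $\Lambda_{v,u}(\e)$ be the projection onto $\xi_\mu(\e)$ in the register $\mc R_v$. Otherwise let $\Lambda_{v,u}(\e)=0$. Put
\[
E_{v,u}(\e)=\Lambda_{v,u}(\e)\prod_{w\ne v}\bigl(1-\Lambda_{w,u}(\e)\bigr).
\]
For fixed $u$ and $\e$, these are mutually orthogonal projections.

Let $X_w$ be the unitary $\ket y\ket\mu\mapsto\ket{y\oplus\nu(w,\mu)}\ket\mu$ on the answer register and $\mc R_w$. Let $Y$ flip the last bit of $y$.
For $M'\subset V$, define $O(\e,M')$ on $\mc A\otimes\mc R$ as the operator which is block diagonal in $(u,i)$, with blocks
\begin{equation}\label{eq:oracle}
X_s\quad(i=0),\qquad
1+\sum_{v\in V}(X_{g_iv}-1)E_{v,u}(\e)\quad(1\le i\le4),\qquad
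1+\sum_{v\in M'}(Y-1)E_{v,u}(\e)\quad(i=5).
\end{equation}
Finally, define the orthogonal projection
\[
\Pi_M=\sum_u\proj u\otimes\sum_{v\in M}E_{v,u}(0).
\]

\begin{lemma}\label{lem:family}
\begin{enumerate}
\item The operator $O(\e,M')$ is unitary for all $B$ and $\e$.
\item The operator $O(\e_*,M')$ is block diagonal in the basis $\bigotimes_v\ket{\mu_v}$ of $\mc R$. If the names $\nu(v,\mu_v)$ are distinct, the block is the oracle of the resulting named graph with marked set $M'$.
\item For $M'\in\{\emptyset,M\}$ and every unit vector $\psi$,
\[
\|(O(\e_*,M')-O(0,\emptyset))\psi\|\le2|V|^2\e_*+2\|\Pi_M\psi\| .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For fixed $u$, the non-zero projections $E_{v,u}(\e)$ belong to vertices of one parity and act only on registers of that parity.
The corresponding unitaries $X_{g_iv}$ act on $y$ and on registers of the other parity.
They therefore commute with all these projections, and so does $Y$.
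Hence each block in \eqref{eq:oracle} is a direct sum of unitaries.

(2) At $\e=\e_*$, the projection $E_{v,u}$ is the indicator that $v$ is the only vertex named $u$.

(3) We have $\|\Lambda_{v,u}(\e_*)-\Lambda_{v,u}(0)\|\le\e_*$, so $\|E_{v,u}(\e_*)-E_{v,u}(0)\|\le|V|\e_*$.
Summing over $v$ in each block gives $\|O(\e_*,M')-O(0,M')\|\le2|V|^2\e_*$.
It remains to note that $O(0,M)-O(0,\emptyset)=\proj5\,(Y-1)\Pi_M$.
\end{proof}

\subsection{Statement of the estimate}
The \emph{decoupled walk} is the walk of Subsection~\ref{sec:clock} on $\mc A\otimes\mc R$ with $O=O(0,\emptyset)$ and incoming data $\alpha\otimes\eta^{\otimes V}$.
The components of its stationary state are
\[
\psi_1=\Gamma_0\alpha\otimes\eta^{\otimes V},\qquad\psi_{t+1}=\Gamma_tO(0,\emptyset)\psi_t .
\]
The next theorem bounds the part of its comfortability that lies on the marked vertices.

\begin{theorem}\label{thm:dec}
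For $1\le t\le T$ and $B\ge400T^2$,
\[
\E\|\Pi_M\psi_t\|^2\le2\Bigl(\frac{\mathrm eTq}k\Bigr)^k+\frac{32(10T)^4}B,
\]
where the expectation is over the $\pi_i$ and the $\sigma_b$.
\end{theorem}

\subsection{Reduction to subtrees}
Let $\T$ be the $4$-regular tree with root $o$, properly edge-colored with four colors.
Let $\rho:\T\to G$ and $\rho_0:\T\to G_0$ be the color-preserving maps that send $o$ to the roots.
All subtrees below contain $o$.
The \emph{pattern} of a subtree $S$ records which of its vertices have the same image under $\rho$ and which have their image in $M$.

\begin{lemma}\label{lem:local}
Fix $t\le T$.
\begin{enumerate}
\item There are functions $\Phi_S$, independent of $B$ and $G$ and indexed by the subtrees $S$ with at most $2T$ edges, such that
\[
\|\Pi_M\psi_t\|^2=\sum_S\Phi_S(\text{pattern of }S).
\]
\item Let $S_T$ be the ball of radius $T$ about $o$. There are numbers $a_w\ge0$, $w\in S_T$, independent of $B$ and $G$, with $\sum_wa_w\le1$, such that whenever $\rho$ is injective on $S_T$,
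\[
\|\Pi_M\psi_t\|^2=\sum_{w\in S_T:\ \rho(w)\in M}a_w .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $s\in W\subset V$, let $\mc K_W\subset\mc A\otimes\mc R$ be the subspace on which every register outside $W$ is in the state $\eta$.
Since $\xi_\mu(0)\perp\eta$, the projection $\Lambda_{w,u}(0)$ vanishes on $\mc K_W$ for $w\notin W$.
Thus, on $\mc K_W$,
\begin{equation}\label{eq:decouple}
E_{v,u}(0)=0\quad(v\notin W),\qquad
E_{v,u}(0)=\Lambda_{v,u}(0)\prod_{w\in W\setminus\{v\}}\bigl(1-\Lambda_{w,u}(0)\bigr)\quad(v\in W).
\end{equation}
Write $O(0,\emptyset)=Z_*+\sum_{v\in V}\sum_{i=1}^4Z_{v,i}$, where
\[
Z_*=1+\sum_u\proj{u,0}\otimes(X_s-1),\qquad Z_{v,i}=\sum_u\proj{u,i}\otimes(X_{g_iv}-1)E_{v,u}(0).
\]
The operators $Z_*$ and $\Gamma_j$ preserve $\mc K_W$.
By \eqref{eq:decouple}, $Z_{v,i}$ vanishes on $\mc K_W$ if $v\notin W$.
If $v\in W$, it maps $\mc K_W$ into $\mc K_{W\cup\{g_iv\}}$, by a formula that involves only the registers of $W\cup\{g_iv\}$ and their parities.

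A \emph{history} is a sequence $h=(h_1,\ldots,h_{t-1})$ in which $h_j$ is either the symbol $*$ or a pair $(j',i)$ with $0\le j'<j$ and $i\in[4]$.
It defines vertices $w_0,\ldots,w_{t-1}$ of $\T$ as follows.
We put $w_0=o$. We put $w_j=o$ if $h_j=*$, and we let $w_j$ be the neighbor of $w_{j'}$ along color $i$ if $h_j=(j',i)$.
Define $\psi_h$ like $\psi_t$, but with the $j$-th query replaced by $Z_*$ or by $Z_{\rho(w_{j'}),i}$, respectively.
To count each vertex of $G$ once, set $\psi_h=0$ if some $h_j=(j',i)$ has $\rho(w_{j'})=\rho(w_{j''})$ for an index $j''<j'$.
Induction on $t$ gives
\[
\psi_t=\sum_h\psi_h,\qquad\psi_h\in\mc K_{\{\rho(w_0),\ldots,\rho(w_{t-1})\}} .
\]

For two histories $h,h'$, their vertices form a subtree $S$ with at most $2T$ edges.
By \eqref{eq:decouple}, the number $(\Pi_M\psi_h,\psi_{h'})$ is computed using only the registers of $\rho(S)$.
The parity of $\rho(w)$ is the parity of the depth of $w$.
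So this number depends only on $h$, $h'$ and the pattern of $S$. Summing over $h,h'$ proves (1).

If $\rho$ is injective on $S_T$, identify the registers of $\rho(S_T)$ with the vertices of $S_T$.
The expansion shows that $\psi_t\in\mc K_{\rho(S_T)}$ and that, under this identification, $\psi_t$ does not depend on $G$.
Then (2) holds with $a_w=\|\sum_u\proj u\otimes E_{\rho(w),u}(0)\psi_t\|^2$, because these projections are mutually orthogonal for different $w$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dec}}
We show that the expectation is a rational function of $1/B$, evaluate it at $0$, and interpolate.

\smallskip
\noindent\underline{Rationality.}
Let $S$ be a finite subtree, and let $\mc P$ be the partition of its vertices according to their images under $\rho_0$.
Consider a partition that can occur. Its classes have constant parity, and the quotient graph, in which edges with the same color and the same end classes are identified, is connected and properly colored.
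Suppose that it has $n_0$ even classes, $n_1$ odd classes and $l_i$ edges of color $i$. Put $n=n_0+n_1$ and $l=\sum_il_i$.
Write $(B)_j=B(B-1)\cdots(B-j+1)$ and $x=1/B$.
Counting the injective placements of the classes in $G_0$, with the root fixed, gives for $B\ge|S|$
\begin{equation}\label{eq:prob}
\Pr(\mc P)=\frac{(B-1)_{n_0-1}(B)_{n_1}}{\prod_{i=1}^4(B)_{l_i}}
=x^{l-n+1}\,\frac{\prod_{j=1}^{n_0-1}(1-jx)\prod_{j=1}^{n_1-1}(1-jx)}{\prod_{i=1}^4\prod_{j=1}^{l_i-1}(1-jx)} .
\end{equation}
Here $l-n+1\ge0$ by connectedness, and the numerator, including the power of $x$, has degree at most $l$.

Given $G_0$, the distinct edges of color $4$ in the quotient carry independent copies of $\sigma_b$.
Together with $\mc P$ they determine the pattern of $S$.
So the conditional law of the pattern depends only on $\mc P$, and not on $B$.
By Lemma~\ref{lem:local} (1), there is a rational function $f$ such that
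\[
f(1/B)=\E\|\Pi_M\psi_t\|^2\quad(B>2T),\qquad \tilde f(x):=f(x)Q(x)\ \text{ is a polynomial of degree at most }D,
\]
where $Q(x)=\prod_{j=1}^{2T}(1-jx)^4$ and $D=10T$.
By Lemma~\ref{lem:family} (1), $\psi_t$ is a unit vector for every $B$. Hence
\begin{equation}\label{eq:bounded}
0\le\tilde f(1/B)\le1\qquad\text{for all integers }B>2T .
\end{equation}

\smallskip
\noindent\underline{The value at $0$.}
Apply \eqref{eq:prob} to the partition of $S_T$ into singletons.
It shows that $\rho_0$, and therefore $\rho$, is injective on $S_T$ with probability tending to one as $B\to\infty$.
Condition on such a base graph.
For $w\in S_T$, the path from $o$ to $w$ projects to at most $T$ distinct edges of $G_0$.
The vertex $\rho(w)$ can be marked only if one of the $\tau_j$ was chosen on at least $k$ of them.
This has probability at most
\[
\binom Tkq^k\le\vartheta:=\Bigl(\frac{\mathrm eTq}k\Bigr)^k .
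\]
The weights in Lemma~\ref{lem:local} (2) do not depend on the $\sigma_b$. Consequently $\tilde f(0)=f(0)\le\vartheta$.

\smallskip
\noindent\underline{Interpolation.}
Put $x_0=1/(4D^2)$, and let $\|\cdot\|_\infty$ be the supremum norm on $[0,x_0]$.
Markov's inequality for polynomials states that $\|\tilde f'\|_\infty\le2D^2x_0^{-1}\|\tilde f\|_\infty$.
Every point of $[0,x_0]$ is within $x_0^2$ of a point $1/B$ with $B\ge4D^2$. So \eqref{eq:bounded} gives
\[
\|\tilde f\|_\infty\le1+2D^2x_0\|\tilde f\|_\infty=1+\tfrac12\|\tilde f\|_\infty .
\]
Thus $\|\tilde f\|_\infty\le2$ and $\|\tilde f'\|_\infty\le16D^4$.
For $B\ge4D^2=400T^2$ we also have $Q(1/B)\ge1-4T(2T+1)/B\ge1/2$. We conclude that
\[
f(1/B)\le2\tilde f(1/B)\le2\vartheta+32D^4/B .
\]
This proves Theorem~\ref{thm:dec}.\qed

\section{Proof of the main results}\label{sec:proofs}
\subsection{Discrepancy and comfortability}
The following lemma says that a weak perturbation changes the scattering matrix appreciably only if the comfortability is large.
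For the walks of Subsection~\ref{sec:clock}, it is a stationary form of the hybrid argument of \cite{BBBV}.

\begin{lemma}\label{lem:disc}
Let $U,U'$ be walks on the same spaces, with scattering matrices $\Sigma,\Sigma'$.
Let $\|\alpha\|=1$, and let $\phi$ solve \eqref{eq:stat} for $U$. Then
\[
\|\Sigma'\alpha-\Sigma\alpha\|^2\le2\sqrt{1+\mc E(U',\alpha)}\;\|(U'-U)(\phi\oplus\alpha)\| .
\]
\end{lemma}
\begin{proof}
Let $\phi'$ be the minimal solution for $U'$, and put $\varphi=\phi\oplus\alpha$ and $\varphi'=\phi'\oplus\alpha$.
Unitarity and \eqref{eq:stat} give
\[
(U'\varphi,U'\varphi')=(\phi,\phi')+1,\qquad(U\varphi,U'\varphi')=(\phi,\phi')+(\Sigma\alpha,\Sigma'\alpha).
\]
Subtracting, we obtain $\|\Sigma'\alpha-\Sigma\alpha\|^2=2\operatorname{Re}\,((U'-U)\varphi,U'\varphi')$.
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We may assume $T\ge1$. Take $B=B_*$.
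By \eqref{eq:param}, a sufficiently small $c$ makes $\mathrm eTq/k\le\mathrm e^{-40}$, and then $(\mathrm eTq/k)^k\le N^{-1}$.
Condition~\ref{cond} gives $T\le cN^{1/7}\log N$, so $B_*\ge400T^2$ when $\delta_0$ is small.
Theorem~\ref{thm:dec} yields
\[
\E\|\Pi_M\psi_t\|^2\le CT^4N^{-9/10}\qquad(1\le t\le T).
\]

Let $\hat\beta_0$ be the outgoing data of the decoupled walk.
For $M'\in\{\emptyset,M\}$, let $\hat\beta_{M'}$ be the outgoing data of the walk with $O=O(\e_*,M')$ and the same incoming data.
All three walks have comfortability $T$, and $|V|^2\e_*\le N^{-2}$.
Lemma~\ref{lem:disc}, formula \eqref{eq:clock} and Lemma~\ref{lem:family} (3) give
\[
\|\hat\beta_{M'}-\hat\beta_0\|^2\le2\sqrt{1+T}\,\Bigl(8\sum_{t=1}^T\bigl(N^{-4}+\|\Pi_M\psi_t\|^2\bigr)\Bigr)^{1/2}.
\]
By Jensen's inequality and the triangle inequality,
\begin{equation}\label{eq:final}
\E\|\hat\beta_M-\hat\beta_\emptyset\|^2\le CT^3N^{-9/20}\le CN^{-3/140}(\log N)^3 .
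\end{equation}

By Lemma~\ref{lem:family} (2), the left side of \eqref{eq:final} is an average, over $G$ and over independent uniform strings $\mu_v$, of the squared distance between the two final states in the block $(\mu_v)_{v\in V}$.
The names are distinct with probability at least $1-N^2\e_*^2\ge3/4$.
Together with Lemma~\ref{lem:gap}, this shows that with probability at least $1/2$ we obtain a named graph for which $(G,M)$ is admissible.
For some outcome in this event,
\[
\|\beta(G,M)-\beta(G,\emptyset)\|^2\le2CN^{-3/140}(\log N)^3 .
\]
Since $3/140>1/50$, the right side is at most $N^{-1/50}$ when $\delta_0$ is small.\qed

\subsection{Proof of Corollaries~\ref{cor:mix} and \ref{cor:hit}}
Consider an algorithm which outputs a string, using at most $ct_*$ queries.
Append one query that writes into a fresh register whether this string is marked.
After decreasing $c$ and $\delta_0$, Theorem~\ref{thm:main} applies to the extended algorithm.
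In $\beta(G,\emptyset)$ the fresh register is zero. Hence there is an admissible pair such that
\begin{equation}\label{eq:find}
\Pr(\text{the output with the oracle $O_{G,M}$ lies in }M)\le N^{-1/50}.
\end{equation}

A sampler for $O_{G,\emptyset}$ can be run with $O_{G,M}$ by suppressing its queries with $i=5$.
The uniform distribution gives mass at least $1-N^{-1/20}$ to $M$, so \eqref{eq:find} proves the lower bound of Corollary~\ref{cor:mix}.
The lazy walk gives the upper bound.

Part (1) of Corollary~\ref{cor:hit} is immediate from Theorem~\ref{thm:main}, and part (2) follows from \eqref{eq:find}.
An algorithm for (3) also solves (2).\qed

\subsection{Proof of Theorem~\ref{thm:comf}}
Let $\mc E$ be the largest of the comfortabilities in the statement, over the finitely many admissible pairs, and put $K=\lfloor64\mc E\rfloor+1$.
We send in a wave packet of length $K$, as in \cite{BJY}.
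Identify $\mc H^\sharp$ with $\mc H^\flat$, and work in $\mc H_0\oplus(\mc H^\flat)^{\oplus K}$.
At step $t=1,\ldots,K$, apply the walk to $\mc H_0$ and the $t$-th summand.
This takes $jK$ queries, and by \eqref{eq:stat} it maps
\[
K^{-1/2}(\phi\oplus\alpha\oplus\cdots\oplus\alpha)\longmapsto K^{-1/2}(\phi\oplus\Sigma\alpha\oplus\cdots\oplus\Sigma\alpha).
\]
Start instead from $K^{-1/2}(0\oplus\alpha\oplus\cdots\oplus\alpha)$, which does not depend on the oracle.
The final state is then within $2\sqrt{\mc E/K}\le1/4$ of $K^{-1/2}(0\oplus\Sigma\alpha\oplus\cdots\oplus\Sigma\alpha)$.
So, for every admissible pair, the final states for $M$ and for $\emptyset$ are at distance at least $1/2$.
Theorem~\ref{thm:main} gives $64j(1+\mc E)\ge jK>c\,\delta^{-1}\log N$.\qed

\appendix
\section{Chains on a known state space}\label{app:known}
We prove Corollary~\ref{cor:known}.
Identify the non-zero strings with the integers $1,\ldots,2^\ell-1$, and put $|u|=\lfloor\log_2u\rfloor$.
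For $G\in\mc G(N,\delta)$, form a network with the following edges:
\begin{itemize}
\item the edges of $G$, each of conductance $1$;
\item an edge $\{u,\lfloor u/2\rfloor\}$ of conductance $8^{-|u|}$ for each $u\ge2$;
\item an edge $\{1,s\}$ of conductance $1$, omitted if $s=1$.
\end{itemize}
Take the lazy random walk on this network.
Each state has at most eight neighbors, and $\pi(u)$ is proportional to the total conductance $\chi(u)$ at $u$. We have
\[
8^{-\ell}\le\chi(u)\le4\cdot\mathbf 1_V(u)+\mathbf 1_{\{1,s\}}(u)+2\cdot8^{-|u|},\qquad\sum_u\chi(u)\le4|V|+3 .
\]
Hence $\log(1/\pi_*)=\Theta(\log N)$.

Let $f$ be real with mean zero on $V$, and let $\mc D(f)$ be its Dirichlet energy in the network.
The gap of $G$ gives $\sum_{v\in V}f(v)^2\le\mc D(f)/(8\delta)$. Also $f(1)^2\le2\mc D(f)+2f(s)^2$.
If $\nabla_0,\nabla_1,\ldots$ are the increments of $f$ along the path $u,\lfloor u/2\rfloor,\ldots,1$, then
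\[
(f(u)-f(1))^2\le\sum_j2^{j+1}\nabla_j^2 .
\]
A state has at most $2^j$ descendants at distance $j$ in this binary tree, and $\sum_{j\ge0}2^j8^{-j}2^{j+1}=4$. Therefore
\[
\sum_u8^{-|u|}(f(u)-f(1))^2\le4\mc D(f).
\]
Since $\sum_u8^{-|u|}\le4/3$, these estimates give $\sum_u\chi(u)f(u)^2\le C\delta^{-1}\mc D(f)$.
So the spectral gap of the chain is at least $c\delta$.

A row of the chain is determined by $\omega(u,0),\ldots,\omega(u,4)$.
One query to the row oracle is thus simulated, with uncomputation, by ten queries to $O_{G,M}$.
For an admissible pair we have $|V|\ge N^{1/20}$, because $s\notin M$. Hence $\pi(M)\ge4|M|/(4|V|+3)\ge3/4$.
A sample within distance $1/2$ of $\pi$ lies in $M$ with probability at least $1/4$.
By \eqref{eq:find}, producing it requires $\Omega(\delta^{-1}\log N)$ queries.\qed

\end{document}
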